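\documentclass{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lam}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Semiclassical limits for NLS and DNLS]{Semiclassical limits for the focusing and the derivative nonlinear Schr\"odinger equations with general initial data}
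\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic and the derivative nonlinear Schr\"odinger equations in the semiclassical regime. For the focusing equation we prove that, for a given phase and almost every amplitude in a weighted Sobolev space, the mass density has a limit at all times. The limit solves an explicit quadratic minimization problem, which is a weak form of the kinetic equation for a soliton gas. When the phase vanishes the limit is stationary, in contrast with the known behavior of analytic data. For the derivative equation we obtain the limit for every amplitude in $H^{2,2}(\R)$ and nondecreasing phases. Nothing is assumed about the shape or the spectrum of the data. The proofs use the subharmonicity of the transfer matrix between two points of space-time, together with a virial identity for commuting flows in the first case and a trace formula in the second.
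\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the limit as $\hbar\downarrow0$, at all times, of the mass density for the focusing nonlinear Schr\"odinger equation (NLS) and the derivative nonlinear Schr\"odinger equation (DNLS),
\begin{gather}
i\hbar u_t+\tfrac{\hbar^2}{2}u_{xx}+|u|^2u=0,\label{NLS}\\
i\hbar u_t+\tfrac{\hbar^2}{2}u_{xx}+\tfrac{i\hbar}{2}\,(|u|^2u)_x=0,\label{DNLS}
\end{gather}
with initial data
\begin{equation}\label{data}
u(x,0)=A(x)\,e^{iS(x)/\hbar}.
\end{equation}
Throughout, the phase $S$ is real and smooth, and its derivatives of positive order are bounded. The amplitude $A$ is complex and has finite regularity.

Both equations are integrable \cite{ZS,KN}. Jenkins, Liu, Perry and Sulem \cite{JLPS} proved global well-posedness and soliton resolution for DNLS on an open and dense subset of $H^{2,2}(\R)$, and Borghese, Jenkins and McLaughlin \cite{BJM} proved soliton resolution for NLS with generic data. These theorems fix a datum, which may be large, and describe the solution once its finitely many solitons have separated. They do not describe how a large solution gets there. After rescaling $x$ and $t$ by $\hbar$, problem \eqref{NLS}--\eqref{data} asks exactly this: the mass and the time are of order $1/\hbar$, and in the focusing case so is the number of interacting solitons.

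The first all-time result of this kind is due to Lax and Levermore \cite{LL} for KdV. Their method was extended by Venakides \cite{Ve}, and by Jin, Levermore and McLaughlin \cite{JLM} to the defocusing NLS. It relies on a self-adjoint Lax operator and on data with a single well or bump. For the Benjamin--Ono equation, G\'erard \cite{G2} treated general data by an explicit formula.

For \eqref{NLS} the Lax operator is not self-adjoint and the formal limit system is elliptic. That system gives the limit for short times when the data are analytic \cite{G1,Th}, but it is ill-posed in Sobolev spaces \cite{Me}. Kamvissis, McLaughlin and Miller \cite{KMM} and Tovbis, Venakides and Zhou \cite{TVZ} went past the breaking time for special analytic families, and Jenkins and McLaughlin \cite{JM} analyzed the square barrier. The Lax--Levermore method reaches the odd flows of the focusing hierarchy \cite{EJLM}, but not \eqref{NLS} itself. Numerically, a loss of analyticity changes the solution at once \cite{CM}. For equations of DNLS type, see \cite{DLT} for the limit before breaking and \cite{DM} for the modulation theory and the spectral problem. To our knowledge, an all-time limit for a general class of Sobolev data has not been obtained before for either equation.

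\subsection{The focusing equation}

Fix an integer $k\ge2$ and consider the Hilbert spaces
\[
B=\{f: e^{\langle x\rangle}f\in H^k(\R)\},\qquad
H=\{f:\langle x\rangle e^{\langle x\rangle}f\in H^{k+1}(\R)\}.
\]
The inclusion $H\subset B$ is Hilbert--Schmidt, since $\langle x\rangle^{-1}$ and its derivatives are in $L^2$. Let $\xi$ be the sum of a real orthonormal basis of $H$ with independent standard Gaussian coefficients. The series converges almost surely in $B$, and the law of $\xi$ gives positive mass to every ball of $B$.

We first describe the limit. Given $A\in B$, put
\[
D=\{(y,\kappa):0<\kappa<|A(y)|\},\qquad d\nu=\frac{dy\,d\kappa}{\pi},\qquad
z(y,\kappa)=-\frac{S'(y)}2+i\sqrt{|A(y)|^2-\kappa^2}.
\]
A point of $D$ labels a soliton that starts at $y$ and has eigenvalue $z$. Note that $4\int_D\imag z\,d\nu=\|A\|_{L^2}^2$. For $\vartheta:D\to[0,1]$ and $\lam\in\C^+$, define the Green potential
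\[
g[\vartheta](\lam)=\int_D G(\lam,z)\,\vartheta\,d\nu,\qquad G(\lam,z)=\log\Big|\frac{\lam-\bar z}{\lam-z}\Big|.
\]
Finally, set
\[
g_{y_0}=g[\one_{y>y_0}],\qquad \Phi_y(\lam)=y\imag\lam+g_y(\lam),\qquad \theta(\lam)=\lam x+\lam^2t .
\]

\begin{problem}\label{P1}
Given $x,t\in\R$, find a measurable $\vartheta:D\to[0,1]$ which minimizes
\[
\int_D\Big(\imag\theta(z)-\Phi_y(z)+\tfrac12\,g[\vartheta](z)\Big)\,\vartheta\,d\nu .
\]
\end{problem}

A minimizer $\vartheta_{x,t}$ exists, and the measure $\mu_{x,t}=z_*(\vartheta_{x,t}\,\nu)$ does not depend on its choice (Proposition \ref{prop:limit}). Our main result is the following.

\begin{theorem}\label{thm:NLS}
Let $A_0\in B$ and $p\ge0$. Let $u^\hbar$ solve \eqref{NLS} with amplitude $A^\hbar=A_0+\hbar^p\xi$ in \eqref{data}, and put $A=\lim_{\hbar\to0}A^\hbar$. Let $\hbar\to0$ along a sequence with $\hbar_n\le n^{-c}$ for some $c>0$. Then almost surely, for all $(x,t)\in\R^2$,
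\begin{equation}\label{mass.limit}
\int_x^\infty|u^\hbar(x',t)|^2\,dx'\longrightarrow \mathfrak m(x,t):=4\int_{\C^+}\imag z\;d\mu_{x,t}(z).
\end{equation}
Moreover, the measures $\mu^\hbar_{x,t}$ of \eqref{mu}, which count the solitons to the right of $x$ at time $t$, converge vaguely to $\mu_{x,t}$.
\end{theorem}

For $p=0$ the amplitude does not depend on $\hbar$, and the theorem concerns almost every $A\in B$. For $p>0$ it concerns every $A_0\in B$, perturbed by noise as small as any prescribed power of $\hbar$. Passing to subsequences gives convergence in probability when $\hbar\to0$ without restriction. By the conservation of mass, the momentum density $\hbar\imag(\bar u^\hbar u^\hbar_x)$ converges to $\partial_t\mathfrak m$ as a distribution.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:NLS}, the following hold almost surely.
\begin{itemize}
\item[(i)] If $S(x)=vx$, then $|u^\hbar(\cdot,t)|^2\rightharpoonup|A(\cdot-vt)|^2$ for every $t$.
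\item[(ii)] For general $S$, and any $v$ with $\int_{\{S'=v\}}|A|^2=0$,
\[
\lim_{t\to+\infty}\mathfrak m(vt,t)=\int_{\{S'>v\}}|A|^2\,dy .
\]
\end{itemize}
\end{corollary}

Part (ii) is the macroscopic form of soliton resolution. Part (i) with $v=0$ says that a typical datum does not focus at all on the macroscopic scale. This agrees with the picture of modulational instability as a gas of solitons at rest \cite{GAZ}.

\begin{remark}
The exceptional set cannot be removed. For $S=0$ and the analytic amplitude $\sech 2x$, the short-time limit solves $\rho_t+(\rho v)_x=0$, $v_t+vv_x=\rho_x$ (see \cite{G1,Th}), and is not stationary.
\end{remark}

\begin{remark}
The optimality conditions \eqref{EL} place the soliton with label $(y,\kappa)$ at a point $x$ where $\imag\theta(z)+g[\vartheta_{x,t}](z)=\Phi_y(z)$. Suppose that this defines smooth trajectories with velocities $v(x,t,\lam)$, and let $f=-\partial_x\mu_{x,t}$. Differentiation then gives
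\[
f_t+(vf)_x=0,\qquad
v(\lam)=-2\real\lam+\frac1{\imag\lam}\int G(\lam,z)\big(v(\lam)-v(z)\big)f(dz).
\]
This is the kinetic equation of El and Kamchatnov \cite{EK}. We neither prove nor use such smoothness.
\end{remark}

\subsection{The derivative equation}

For \eqref{DNLS} with a nondecreasing phase there is no exceptional set. Let $A\in H^{2,2}(\R)=\{f\in H^2:x^2f\in L^2\}$. For $\lam\in\C$ put
\begin{equation}\label{hy}
h_y(\lam)=\int_y^\infty\Big(\Big|\imag\sqrt{(\lam+\tfrac12S')^2+\lam|A|^2}\Big|-|\imag\lam|\Big)dy',
\qquad \Psi_y=y\,|\imag\lam|-h_y .
\end{equation}

\begin{problem}\label{P2}
Given $x,t\in\R$, find a harmonic function $h$ on $\C\setminus\R$ with the following properties:
\begin{itemize}
\item[(i)] $h(\bar\lam)=h(\lam)$ and $0\le h\le h_{-\infty}$.
\item[(ii)] With $\Psi=(x+2t\real\lam)|\imag\lam|-h$, the function $|\Psi-\Psi_y|$ is subharmonic on $\C$ for every $y\in\R$.
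\end{itemize}
\end{problem}

Here and below, functions that agree almost everywhere are identified.

\begin{theorem}\label{thm:DNLS}
Let $A\in H^{2,2}(\R)$, suppose that $S'\ge0$, and let $u^\hbar$ solve \eqref{DNLS}--\eqref{data}. For every $(x,t)\in\R^2$, Problem \ref{P2} has exactly one solution $h$, and
\[
\lim_{\hbar\downarrow0}\int_x^\infty|u^\hbar(x',t)|^2\,dx'=\frac4{\pi^2}\int_{\C^+}h(\lam)\,\frac{d^2\lam}{|\lam|^2}.
\]
\end{theorem}

The case $S=0$ is the zero dispersion limit of DNLS for an arbitrary fixed datum in $H^{2,2}$. We do not treat DNLS when $S'$ takes negative values. Neither theorem describes the oscillations of $u^\hbar$ pointwise.

We end the introduction with an outline of the proofs. The logarithm of the norm of the transfer matrix between two points of space-time is subharmonic in $\lam$. If the two Jost solutions are not exponentially close to parallel, this logarithm is essentially the absolute value of a difference (Lemma \ref{lem:transfer}). In the limit we get a family of inequalities, and Lemma \ref{lem:compare} shows that they have at most one solution. Section \ref{sec:NLS} deduces Theorem \ref{thm:NLS} from a bound on the angle between the Jost solutions. That bound is proved in section \ref{sec:prob}. At time zero it comes from a local perturbation of the potential. At later times it comes from the identity \eqref{virial}, which we integrate by parts in the Gaussian measure with the help of Appendix \ref{app}. For DNLS the angle is controlled by the trace formula for the mass (section \ref{sec:DNLS}).

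Several ingredients have antecedents. Problem \ref{P1} is of Lax--Levermore type, and Green potentials appear in the spectral theory of soliton gases \cite{ET,KT}. The function $\Phi_y$ corresponds to the change of coordinates of Doyon, Spohn and Yoshimura \cite{DSY}. Subharmonicity of Lyapunov exponents was exploited by Craig and Simon \cite{CS}, and the inequalities in Problem \ref{P2} resemble Kru\v zkov's entropy conditions \cite{Kr}. That small random perturbations control non-self-adjoint resolvents and produce a Weyl law is due to Hager \cite{Ha}; see \cite{BM} for systems. The flows of section \ref{sec:virial} are of the kind used by Killip and Vi\c san \cite{KV}, and \eqref{local.virial} is a case of the classical formula for second derivatives of the tau function (cf.\ \cite{FNR}). The semicontinuity argument of section \ref{sec:DNLS} follows the pattern of Killip and Simon \cite{KS}.

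\subsection*{Notation Index}
\begin{itemize}
\item[$\sigma_3,\ Q$] The matrices $\begin{psmallmatrix}1&0\\0&-1\end{psmallmatrix}$ and $\begin{psmallmatrix}0&u\\-\bar u&0\end{psmallmatrix}$
\item[$\psi^\pm,\ m^\pm$] Jost solutions and their normalized versions
\item[$a,\ T$] Wronskian of the Jost solutions, and transfer matrix
\item[$\Phi^\hbar,\ \Theta,\ d^\hbar$] See \eqref{defs}
\item[$H^{1,1}$] The space of $f\in H^1$ with $xf\in L^2$
\end{itemize}

\section{Preliminaries}

\subsection{Jost solutions}

Each equation is the compatibility condition of a system $\hbar\psi_x=U\psi$, $\hbar\psi_t=V\psi$. For NLS,
\[
U=-i\lam\sigma_3+Q,\qquad V=\lam U+\tfrac i2\sigma_3(\hbar Q_x+|u|^2).
\]
For DNLS, with $\lam=\zeta^2$,
\[
U=-i\lam\sigma_3+\zeta Q,\qquad V=(\lam-\tfrac12|u|^2)U+\tfrac{i\hbar}2\zeta\sigma_3Q_x .
\]
Both equations are globally well-posed in $H^{2,2}$ and conserve the mass; for DNLS see \cite{JLPS2}.

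We use the following standard facts \cite{ZS,KN,JLPS}. For $\lam\in\C^+$, with $\zeta$ in the first quadrant, the system has solutions $\psi^\pm=e^{\pm i\theta/\hbar}m^\pm$ such that $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. The vectors $m^\pm(x,t,\lam)$ are holomorphic in $\lam$. They are given by Volterra series in the restriction of $u(\cdot,t)$ to the corresponding half-line, and these series converge for $L^1$ potentials. The Wronskian $a(\lam)=\det(\psi^-,\psi^+)$ does not depend on $(x,t)$, and its zeros are the eigenvalues.

For points $P,P'$ of space-time, let $T(P,P')$ be the matrix which takes $\psi(P')$ to $\psi(P)$ for every solution $\psi$. It has determinant one and is entire in $\lam$ for NLS, and in $\zeta$ for DNLS. Define
\begin{equation}\label{defs}
\Phi^\hbar=-\hbar\log|\psi^+|,\qquad \Theta=\frac{|\psi^+|\,|\psi^-|}{|a|}\ge1,\qquad d^\hbar(P,P')=\hbar\log\|T(P,P')\|.
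\end{equation}
Thus $1/\Theta$ is the sine of the angle between the Jost solutions.

\begin{lemma}\label{lem:transfer}
If $a(\lam)\neq0$, then
\[
0\le d^\hbar(P,P')-|\Phi^\hbar(P)-\Phi^\hbar(P')|\le\hbar\log\big(\Theta(P)+\Theta(P')\big).
\]
\end{lemma}

\begin{proof}
For the left inequality, apply $T$ and $T^{-1}$ to $\psi^+$, and note that $\|T^{-1}\|=\|T\|$. For the right one, expand a unit vector in the basis $\psi^\pm(P')$. This gives
\begin{equation}\label{T.bound}
\|T\|\le\frac{|\psi^-(P)||\psi^+(P')|+|\psi^+(P)||\psi^-(P')|}{|a|}
=\Theta(P)\frac{|\psi^+(P')|}{|\psi^+(P)|}+\Theta(P')\frac{|\psi^+(P)|}{|\psi^+(P')|}. \qedhere
\end{equation}
\end{proof}

\subsection{A comparison principle}

We recall three facts. First, the logarithm of the norm of a holomorphic vector or matrix is subharmonic. Second, a sequence of subharmonic functions on a domain that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_\loc$ to a subharmonic function \cite[Theorem 4.1.9]{Ho}. An $L^1_\loc$ bound on the positive parts implies the local upper bound. Third, a locally bounded subharmonic function $f$ is in $H^1_\loc$, and $\int\nabla f\cdot\nabla\varphi\le0$ for every compactly supported $\varphi\ge0$ in $H^1$.

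\begin{lemma}\label{lem:compare}
Let $F$, $\widetilde F$ and $F_y$, $y\in\R$, be real functions on an open set $\Omega\subset\C$. Suppose that:
\begin{itemize}
\item[(i)] For each $y$, the functions $F-F_y$ and $\widetilde F-F_y$ are in $H^1_\loc\cap L^\infty_\loc$ and have subharmonic absolute values.
\item[(ii)] For each compact $K\subset\Omega$ and each $\eta>0$, there is a finite set $Y$ such that $\min_{y\in Y}|\frac12(F+\widetilde F)-F_y|\le\eta$ almost everywhere on $K$.
\end{itemize}
Then $|F-\widetilde F|$ is subharmonic on $\Omega$.
\end{lemma}

\begin{proof}
Put $w=F-\widetilde F$. Let $0\le\phi\in C_0^\infty(\Omega)$, and choose $Y$ for $K=\operatorname{supp}\phi$ and a given $\eta$. Set
\[
b_y=\big(\min(F-F_y,\,F_y-\widetilde F)\big)_+,\qquad b=\sum_{y\in Y}b_y .
\]
By (ii), $b\ge\eta$ on $K\cap\{w\ge4\eta\}$. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,4\eta]$ and $\beta=1$ on $[5\eta,\infty)$. The functions $\varphi_y=\phi\,\beta(w)\,b_y/\max(b,\eta)$ are nonnegative, belong to $H^1$, and add up to $\phi\,\beta(w)$.

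On $\{b_y>0\}$ we have $w=|F-F_y|+|\widetilde F-F_y|$, so the gradients of the two sides agree almost everywhere there. On the complement, $\nabla\varphi_y=0$ almost everywhere. Hence (i) gives $\int\nabla w\cdot\nabla\varphi_y\le0$. Summing over $y$,
\[
\int\beta(w)\,\nabla w\cdot\nabla\phi\le-\int\phi\,\beta'(w)|\nabla w|^2\le0 .
\]
Letting $\eta\to0$ shows that $w_+$ is subharmonic. By symmetry, so is $(-w)_+$.
\end{proof}

\section{The Limit for the Focusing Equation}\label{sec:NLS}

In this section we reduce Theorem \ref{thm:NLS} to a statement about the angle between the Jost solutions. For NLS, the $x$-equation gives
\begin{equation}\label{monotone}
\hbar\,\partial_x|m^+|^2=4\imag\lam\,|m_1^+|^2,\qquad \hbar\,\partial_x|m^-|^2=-4\imag\lam\,|m_2^-|^2 .
\end{equation}
Hence $|a|\le|m^\pm|\le1$, and the functions $g^\hbar_\pm=-\hbar\log|m^\pm|$ are nonnegative and superharmonic in $\lam$. We define
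\begin{equation}\label{mu}
\mu^\hbar_{x,t}=-\frac1{2\pi}\Delta_\lam\, g^\hbar_+(x,t,\cdot).
\end{equation}
The mean of $\log|\langle m^+,\omega\rangle|$ over unit vectors $\omega\in\C^2$ is $\log|m^+|$ plus a constant. So $\mu^\hbar_{x,t}$ is $\hbar$ times the eigenvalue counting measure of the spectral problem on $(x,\infty)$, averaged over the boundary conditions $\langle\psi(x),\omega\rangle=0$.

For $y\le x$ put
\[
\Gamma(x,y)=|\psi^+(x,0)|\,|\psi^-(y,0)|/|a| .
\]

\begin{definition}
A point $\lam\in\C^+$ is \emph{regular}, for a given $\xi$ and a given sequence $\hbar\to0$, if $\hbar\log\sup_{y\le x}\Gamma(x,y)\to0$ and $\hbar\log\Theta(P)\to0$ for every $P\in\R^2$.
\end{definition}

In section \ref{sec:prob} we will prove:

\begin{proposition}\label{prop:regular}
Under the hypotheses of Theorem \ref{thm:NLS}, almost surely almost every $\lam\in\C^+$ is regular.
\end{proposition}

\subsection{The minimization problem}

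Let
\[
\gamma(y,\lam)=\Big|\imag\sqrt{(\lam+\tfrac12S'(y))^2+|A(y)|^2}\Big| .
\]
For $r\ge0$, consider $\imag w-|\imag\sqrt{w^2+r^2}|$ on $\overline{\C^+}$. This function is continuous, is bounded by $r$, and vanishes on $\R$ and at infinity. It is harmonic off the slit $[0,ir]$, and its normal derivative jumps by $-2\eta/\sqrt{r^2-\eta^2}$ at $w=i\eta$. It therefore equals $\pi^{-1}\int_0^rG(w,i\sqrt{r^2-\kappa^2})\,d\kappa$. It follows that
\begin{equation}\label{gy}
g_y(\lam)=\int_y^\infty\big(\imag\lam-\gamma(y',\lam)\big)\,dy',\qquad \partial_y\Phi_y=\gamma\in[0,\imag\lam].
\end{equation}
By dominated convergence, $g_{-\infty}$ is continuous on $\overline{\C^+}$ and vanishes on $\R$ and at infinity. Each $g[\vartheta]$ is also continuous, because $g[\vartheta]$ and $g[1-\vartheta]$ are lower semicontinuous and add up to $g_{-\infty}$.

Fix $(x,t)$. Call a superharmonic function $g$ on $\C^+$ \emph{admissible} if $0\le g\le g_{-\infty}$ and $|\imag\theta+g-\Phi_y|$ is subharmonic for every $y$.

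\begin{proposition}\label{prop:limit}
Problem \ref{P1} has a minimizer. With $\Phi=\imag\theta+g[\vartheta]$, every minimizer satisfies, almost everywhere on $D$,
\begin{equation}\label{EL}
\vartheta=0\ \text{ where }\Phi(z)>\Phi_y(z),\qquad \vartheta=1\ \text{ where }\Phi(z)<\Phi_y(z).
\end{equation}
There is exactly one admissible function, and it equals $g[\vartheta]$ for every $\vartheta$ satisfying \eqref{EL}.
\end{proposition}

\begin{proof}
The kernel $G(z,z')$ is in $L^1(\nu\times\nu)$, and the coefficient of the linear term is in $L^1(\nu)$. The functional is therefore continuous on the weak-$*$ compact convex set $\{0\le\vartheta\le1\}$. So a minimizer exists, and its first variation gives \eqref{EL}.

Suppose that \eqref{EL} holds, and fix $y_0$. The function $f=\Phi-\Phi_{y_0}$ is continuous, and
\[
\Delta f=2\pi\,z_*\big((\one_{y>y_0}-\vartheta)\,\nu\big).
\]
If $f(z)>0$ and $y\le y_0$, then $\Phi(z)>\Phi_y(z)$ by \eqref{gy}, so $\vartheta=0$. Hence $\Delta f\ge0$ on the open set $\{f>0\}$. In the same way $\Delta f\le0$ on $\{f<0\}$. Thus $|f|$ is subharmonic and $g[\vartheta]$ is admissible.

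Now let $g$ and $\tilde g$ be admissible. On compact subsets of $\C^+$, $\Phi_y$ is uniformly Lipschitz in $y$ and tends to $\pm\infty$ uniformly as $y\to\pm\infty$. So Lemma \ref{lem:compare} applies to $\imag\theta+g$, $\imag\theta+\tilde g$ and $\Phi_y$, and $|g-\tilde g|$ is subharmonic. Since $|g-\tilde g|\le g_{-\infty}$, it vanishes by the maximum principle.
\end{proof}

\subsection{The initial time}

\begin{lemma}\label{lem:initial}
If $\lam$ is regular, then $\Phi^\hbar(y,0,\lam)\to\Phi_y(\lam)$ for every $y$, and $-\hbar\log|a(\lam)|\to g_{-\infty}(\lam)$.
\end{lemma}

\begin{proof}
Every solution of the $x$-equation satisfies
\[
\hbar\,\partial_x(|\psi_1|^2-|\psi_2|^2)\ge2(\imag\lam-|u|)|\psi|^2 .
\]
For large $y$, uniformly in $\hbar$, this gives $|m_1^+|\le|m_2^+|$ on $[y,\infty)$. Since $\hbar\,\partial_xm_2^+=-\bar u\,m_1^+$, we obtain the first of the following bounds, and the second is symmetric:
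\begin{equation}\label{tails}
g^\hbar_+(y,0)\le\int_y^\infty|A^\hbar|\quad(y\gg1),\qquad g^\hbar_-(y,0)\le\int_{-\infty}^y|A^\hbar|\quad(y\ll-1).
\end{equation}
By \eqref{monotone}, the functions $\Phi^\hbar(\cdot,0)$ are uniformly Lipschitz. Let $\phi$ be a locally uniform limit along a subsequence. Since $|\psi^+(x,0)|\le\Gamma(x,y)|\psi^+(y,0)|$ for $y\le x$, regularity implies that $\phi$ is nondecreasing. Lemma \ref{lem:transfer} then gives
\begin{equation}\label{increment}
\phi(y+\ell)-\phi(y)=\lim d^\hbar\big((y+\ell,0),(y,0)\big),\qquad\ell>0 .
\end{equation}

Write $\psi=e^{iS\sigma_3/2\hbar}\varphi$. On $[y,y+\ell]$ the equation becomes $\hbar\varphi'=(U_y+E)\varphi$. Here $U_y$ is a constant matrix whose eigenvalues have real parts $\pm\gamma(y,\lam)$, and $\sup\|E\|\to0$ as $\ell,\hbar\to0$. By Gronwall's inequality, the right side of \eqref{increment} is at most $\ell(\gamma+o(1))$ as $\ell\to0$. The matching lower bound is trivial if $\gamma=0$. If $\gamma>0$, it follows from the inequality
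\[
\hbar\,(|\varphi_1|^2-|\varphi_2|^2)'\ge(2\gamma-o(1))\,|\varphi|^2,
\]
which holds in an eigenbasis of $U_y$. Hence $\phi'=\gamma$, and \eqref{gy} and \eqref{tails} identify $\phi(y)$ as $\Phi_y$.

For the last claim, evaluate
\begin{equation}\label{sum}
-\hbar\log|a|=g^\hbar_++g^\hbar_-+\hbar\log\Theta
\end{equation}
at $(y,0)$. Let $\hbar\to0$, and then let $y\to-\infty$ using \eqref{tails}.
\end{proof}

\subsection{Later times}

\begin{proof}[Proof of Theorem \ref{thm:NLS}, given Proposition \ref{prop:regular}]
Fix $\xi$ such that almost every $\lam$ is regular. For each point of space-time we have $0\le g^\hbar_\pm\le-\hbar\log|a|$, and the right side converges almost everywhere by Lemma \ref{lem:initial}. So all three families are precompact in $L^1_\loc(\C^+)$. By \eqref{sum} the same is true of $\hbar\log\Theta$, which therefore tends to $0$ in $L^1_\loc$. For the same reason, the limits in Lemma \ref{lem:initial} hold in $L^1_\loc$.

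Fix $P=(x,t)$, and let $g$ be any subsequential limit of $g^\hbar_+(P)$. Then $g$ is superharmonic and $0\le g\le g_{-\infty}$. By Lemma~\ref{lem:transfer}, the subharmonic functions $d^\hbar(P,(y,0))$ converge in $L^1_\loc$ to $|\imag\theta+g-\Phi_y|$. Thus $g$ is admissible. By Proposition \ref{prop:limit} and \eqref{sum}, along the full sequence,
\[
g^\hbar_+(P)\to g[\vartheta_{x,t}],\qquad g^\hbar_-(P)\to g[1-\vartheta_{x,t}].
\]
Taking Laplacians gives $\mu^\hbar_{x,t}\to\mu_{x,t}$.

It remains to recover the mass. Let $N^\hbar_+$ and $N^\hbar_-$ be the masses of $u^\hbar(\cdot,t)$ to the right and to the left of $x$. Fix $\hbar$, put $\lam=i\tau$, and let $\tau\to\infty$. The Volterra equations show that $m^+_2\to1$ uniformly and $2\tau m^+_1\to-u$ in $L^2$. Then \eqref{monotone} gives $2\tau g^\hbar_+(P,i\tau)\to N^\hbar_+$. Now $g^\hbar_+$ dominates the Green potential of $\mu^\hbar_{x,t}$, and $\tau G(i\tau,z)\to2\imag z$. By Fatou's lemma, $N^\hbar_+\ge4\int\imag z\,d\mu^\hbar_{x,t}$. The same argument applies on the left, so
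\[
\liminf N^\hbar_+\ge4\int_D\imag z\;\vartheta_{x,t}\,d\nu,\qquad
\liminf N^\hbar_-\ge4\int_D\imag z\,(1-\vartheta_{x,t})\,d\nu .
\]
The right sides add up to $\|A\|_{L^2}^2=\lim(N^\hbar_++N^\hbar_-)$. This proves \eqref{mass.limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On $D$ we have $\imag\theta(z)=(x-tS'(y))\imag z$.

(i) Take $\vartheta=\one_{y>x-vt}$. Then $\Phi(z)=\Phi_{x-vt}(z)$ on $D$, and \eqref{EL} holds because $\Phi_y$ is nondecreasing in $y$. Hence $\mathfrak m(x,t)=\int_{x-vt}^\infty|A|^2$.

(ii) For $x=vt$, conditions \eqref{EL} force $\vartheta=\one_{S'(y)>v}$ outside the set where
\[
t\,|v-S'(y)|\imag z\le|y|\imag z+\sup g_{-\infty}.
\]
The $\nu$-measure of this set tends to $0$ as $t\to\infty$.
\end{proof}

\section{The Angle Between the Jost Solutions}\label{sec:prob}

We now prove Proposition \ref{prop:regular}. Fix $\lam\in\C^+$ and numbers $K,t_0,N\ge1$, and let $\mathcal K$ be the event $\|A^\hbar\|_B\le K$. Throughout this section $\hbar$ is small, and constants may depend on everything except $\hbar$ and $\xi$. We write $\poly$ for any bound of the form $\hbar^{-C}$.

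\subsection{The resolvent at time zero}

Let $L=i\sigma_3(\hbar\partial_x-Q)$ at $t=0$. If $a(\lam)\ne0$, the resolvent $R=(L-\lam)^{-1}$ exists. On either side of the diagonal its kernel is a tensor product of the two Jost solutions, of norm $\hbar^{-1}\Gamma$. When $Q$ is bounded independently of $\hbar$, the norm of a solution changes by a bounded factor over a distance $\hbar$. Restricting the kernel to $[x,x+\hbar]\times[y-\hbar,y]$ therefore gives
\begin{equation}\label{Gamma.R}
\sup_{y\le x}\Gamma(x,y)\le C\|R\| .
\end{equation}
We put $\|R\|=\infty$ if $a(\lam)=0$.

\begin{lemma}\label{lem:resolvent}
There is $C$ such that $\Prob(\mathcal K,\ \|R\|>\hbar^{-C})\le\hbar^N$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a bounded interval.} There is a fixed bounded interval $I$ outside which $|u|\le\frac12\imag\lam$ on $\mathcal K$. The imaginary part of $\langle(L-\lam)f,f\rangle$ gives
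\[
\tfrac12\imag\lam\,\|f\|^2\le\|(L-\lam)f\|\,\|f\|+C\|\one_If\|^2 .
\]
The adjoint satisfies the same inequality. Using both, we find that
\[
\|R\|\le C(1+\|\one_IR\,\one_I\|).
\]
So it suffices to bound $\Gamma(x,y)$ at the $O(\hbar^{-2})$ pairs $y\le x$ in $I\cap\hbar\mathbb Z$.

\emph{Step 2: anti-concentration.} Let $y\in I$, and let $e$ be a unit vector that depends only on $u|_{[y,\infty)}$. We claim that, for $0<\eta<1/10$,
\begin{equation}\label{anti}
\Prob\big(\mathcal K,\ |\det(\psi^-(y),e)|\le\eta\,|\psi^-(y)|\big)\le\poly\cdot\eta .
\end{equation}
Let $\ell$ be a small constant. Let $\phi\ge0$ be a fixed smooth bump, rescaled so that it is supported in $[y-\ell\hbar,y]$ and $\int\phi=\hbar$. Condition on the component of $\xi$ orthogonal in $H$ to the plane $\C\,\phi e^{-iS/\hbar}$. Then $u=u_*+s\phi$, where $u_*$ is fixed and $s\in\C$ is Gaussian with density at most $\poly$. The vector $e$ is fixed too, and so is the unit vector $n$ in the direction of $\psi^-(y-\ell\hbar)$.

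After shifting $s$, we may assume that $s=0$ is compatible with $\mathcal K$. Since $\sup\phi\ge1/\ell$, the event $\mathcal K$ then confines $s$ to a disc $|s|\le C\ell$, with $C$ independent of $\ell$. On this disc the transfer matrix $T_s$ across $[y-\ell\hbar,y]$ satisfies
\[
T_s=1+O(\ell),\qquad \nabla_sT_s=\nabla_s\begin{pmatrix}0&s\\-\bar s&0\end{pmatrix}+O(\ell).
\]
Put $\omega(s)=\det(T_sn,e)$. The event in \eqref{anti} implies $|\omega|\le2\eta$. If $|\det(n,e)|\ge1/2$, this does not happen anywhere on the disc.

Otherwise, $\nabla\omega$ is within $O(\ell)$ of the real-linear map $s\mapsto s\,n_2e_2+\bar s\,n_1e_1$. The norm of this map is $|n_1e_1|+|n_2e_2|\ge|\langle n,e\rangle|\ge\sqrt3/2$. So a fixed real component of $\omega$ has derivative at least $1/2$ in a fixed direction on the whole disc. Hence $\{|\omega|\le2\eta\}$ has area $O(\eta)$, which proves \eqref{anti}.

\emph{Step 3: conclusion.} Apply \eqref{anti} at $x$, with $e$ parallel to $\psi^+(x)$. Apply it again at $y$, with $e$ a unit vector most contracted by the transfer matrix $T$ from $y$ to $x$; then $|Tv|\ge|\det(v,e)|$ for all $v$. Outside an event of probability at most $\poly\cdot\eta$, we obtain on $\mathcal K$
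\[
\Theta(x,0)\le\eta^{-1},\qquad |\psi^-(y)|\le\eta^{-1}|\psi^-(x)|
\]
for all the pairs in Step 1. Hence $\Gamma(x,y)\le\eta^{-2}$. Now take for $\eta$ a large power of $\hbar$.
\end{proof}

\subsection{A virial identity for commuting flows}\label{sec:virial}

On the open set $\mathcal O=\{u\in H^{1,1}:a(\lam)\ne0\}$, define a traceless matrix $M(x)$ by $M\psi^\mp=\pm\psi^\mp$. Then
\begin{equation}\label{M}
\hbar M_x=[U,M],\qquad M^2=1,\qquad \tr MM^*=4\Theta^2-2 .
\end{equation}
The entries of $aM$ are bilinear in $m^+$ and $m^-$. So $M$ is bounded in $x$, and it depends holomorphically on $(u,\bar u)$, regarded as independent variables. Solving the off-diagonal equations in \eqref{M} gives
\begin{equation}\label{offdiag}
\begin{aligned}
M_{12}(x)&=\frac2\hbar\int_x^\infty e^{2i\lam(y-x)/\hbar}\,(uM_{11})(y)\,dy,\\
M_{21}(x)&=-\frac2\hbar\int_{-\infty}^xe^{2i\lam(x-y)/\hbar}\,(\bar uM_{11})(y)\,dy .
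\end{aligned}
\end{equation}
In particular $M_{12},M_{21}\in H^{1,1}$, and $\Theta\to1$ as $|x|\to\infty$. We can therefore define a smooth complex vector field $Z$ on $\mathcal O$ by
\[
Zu=2iM_{12},\qquad Z\bar u=2iM_{21},\qquad\text{that is,}\qquad ZQ=i[\sigma_3,M].
\]
Its complex conjugate acts by $\bar ZQ=-(ZQ)^*=-i[\sigma_3,M^*]$.

\begin{lemma}\label{lem:virial}
The NLS flow preserves $\mathcal O$ and $Z$. Moreover,
\begin{equation}\label{virial}
\bar ZZ\int x^2|u|^2\,dx=\frac{2\hbar^2}{(\imag\lam)^2}\int(\Theta^2-1)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The set $\mathcal O$ is invariant because $a$ is conserved. Along an $H^{2,2}$ solution, $\hbar M_t=[V,M]$. Combining this with \eqref{M} gives
\[
i\hbar\,\partial_tM_{12}+\tfrac{\hbar^2}2\partial_x^2M_{12}+2|u|^2M_{12}+u^2M_{21}=0,
\]
and the companion equation for $M_{21}$. So $(Zu,Z\bar u)$ solves the linearized equation, which says that the flow preserves $Z$. This extends to $\mathcal O$ by continuity.

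We next compute $\bar ZM$. Since $U(\bar\lam)=-U(\lam)^*$, we have $\hbar M^*_x=[U(\bar\lam),M^*]$. Hence $W=M^*/(\lam-\bar\lam)$ satisfies
\[
\hbar W_x-[U(\lam),W]=i[\sigma_3,M^*]=-\bar ZQ .
\]
It follows that $X=\bar ZM+[W,M]$ solves $\hbar X_x=[U,X]$. Because $M^2=1$, it also anticommutes with $M$. Such a solution is a constant combination of $\psi^+\det(\psi^+,\cdot)$ and $\psi^-\det(\psi^-,\cdot)$. Each of these decays at one end of the line and grows at the other, and they grow at opposite ends. Since $X$ is bounded, $X=0$. Thus
\[
\bar ZM=\frac{[M,M^*]}{2i\imag\lam}.
\]
The differential equations for $M$ and $M^*$ also give
\[
Z|u|^2=2i\hbar\,\partial_xM_{11},\qquad \hbar\,\partial_x\tr MM^*=4\imag\lam\,[M,M^*]_{11}.
\]
Combining the last three identities with \eqref{M}, we obtain
\begin{equation}\label{local.virial}
\bar ZZ|u|^2=\frac{\hbar^2}{(\imag\lam)^2}\,\partial_x^2(\Theta^2).
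\end{equation}
The left side is integrable against $1+x^2$, and both $\Theta^2-1$ and its derivative vanish at $\pm\infty$. Integrating against $x^2$ yields \eqref{virial}.
\end{proof}

\subsection{Propagation in time}

\begin{lemma}\label{lem:later}
There is $C$ such that
\[
\Prob\Big(\mathcal K,\ \sup_{x\in\R,\,|t|\le t_0}\Theta(x,t)>\hbar^{-C}\Big)\le2\hbar^N .
\]
\end{lemma}

\begin{proof}
We regard all objects as functions of the amplitude $A^\hbar\in B$. Multiplication by $e^{\pm iS/\hbar}$ has norm at most $\poly$ on each space used below.

\emph{Step 1: a cutoff.} Let $R_0$ be the resolvent for $u=0$. Then $R-R_0=iR\sigma_3QR_0$ and $\|QR_0\|_\HS\le C\hbar^{-1/2}\|u\|_{L^2}$. Choose a smooth $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\chi=\chi_0\big(K^{-2}\|A^\hbar\|_B^2\big)\,\chi_0\big(\hbar^{C_1}\|R-R_0\|_\HS^2\big),
\]
with $\chi=0$ where $a(\lam)=0$. By Lemma \ref{lem:resolvent}, we can fix $C_1$ so that $\Prob(\mathcal K,\ \chi\ne1)\le\hbar^N$. Define $\widetilde\chi$ in the same way, with both arguments divided by $3$. Then $\widetilde\chi=1$ near the support of $\chi$.

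\emph{Step 2: bounds on $Z$ at time zero.} On the support of $\widetilde\chi$ we have $\|R\|\le\poly$. By a Neumann series, this bound persists when $u$ and $\bar u$ are perturbed independently by a fixed large power of $\hbar$, in the norm of either $B$ or $H^{1,1}$. The proof of \eqref{Gamma.R} did not use the relation between $u$ and $\bar u$. Hence $\|M\|_{L^\infty}\le\poly$ on these complex neighborhoods.

On the neighborhoods in $B$, equation \eqref{M} then gives $\|M\|_{W^{k,\infty}}\le\poly$. The convolutions in \eqref{offdiag} gain a derivative, and they preserve the weight $e^{\langle x\rangle}$ for small $\hbar$. By Cauchy's estimates, the following maps and their first three derivatives are bounded by $\poly$ on the support of $\widetilde\chi$:
\[
\chi,\widetilde\chi:B\to\R,\qquad Z:B\to e^{-\langle x\rangle}H^{k+1},\qquad Z:H^{1,1}\to H^{1,1}.
\]

\emph{Step 3: bounds on the flow.} Let
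\[
F=\int_{-t_0}^{t_0}\!\int x^2|u(x,t)|^2\,dx\,dt .
\]
Mass and energy conservation, the Gagliardo--Nirenberg inequality, and $|\frac d{dt}\|xu\|_{L^2}|\le\hbar\|u_x\|_{L^2}$ give $\|u(t)\|_{H^{1,1}}\le\poly$ for $|t|\le t_0$ on the support of $\widetilde\chi$. In particular $F\le\poly$ there. By Gronwall's inequality, the first three derivatives of $F$ on $H^{1,1}$ are at most $e^{\poly}$. Lemma \ref{lem:virial} gives
\begin{equation}\label{ZZF}
\bar ZZF=\frac{2\hbar^2}{(\imag\lam)^2}\int_{-t_0}^{t_0}\!\int(\Theta^2-1)\,dx\,dt .
\end{equation}

\emph{Step 4: integration by parts.} Let $Z_\Lambda=\chi_0(x^2/\Lambda^2)Z$. By Step 2, $Z-Z_\Lambda$ and its first derivative, as maps from $B$ to $H^{1,1}$, are at most $e^{-\Lambda/2}\,\poly$. Write
\[
\bar ZZF=D^2F[\bar Z,Z]+DF\big[DZ[\bar Z]\big],
\]
and replace the occurrences of $Z$ by $Z_\Lambda$ one at a time, starting with $\bar Z$. This shows that
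\[
|\bar ZZF-\bar Z_\Lambda Z_\Lambda F|\le e^{\poly}e^{-\Lambda/2}\le1
\]
on the support of $\chi$, if $\Lambda=\hbar^{-C_2}$ with $C_2$ large.

As a vector field in the variable $\xi$, $Z_\Lambda$ acquires a factor $\hbar^{-p}$. It takes values in $H$, and as a map from $B$ to $H$ it is bounded by $\poly$ together with its first three derivatives. Apply Lemma \ref{lem:gauss} to $\chi$, to $\widetilde\chi F$, and to the real and imaginary parts of $\widetilde\chi Z_\Lambda$. The bound in that lemma involves only the supremum of $\widetilde\chi F$, so $|\E[\chi\,\bar Z_\Lambda Z_\Lambda F]|\le\poly$. By \eqref{ZZF},
\[
\E\Big[\chi\int_{-t_0}^{t_0}\!\int(\Theta^2-1)\,dx\,dt\Big]\le\poly .
\]

\emph{Step 5: conclusion.} By Markov's inequality and Step 1, the double integral is at most $\poly$ on $\mathcal K$, outside an event of probability at most $2\hbar^N$. The matrix $V-\lam U$ is anti-Hermitian, and $\|u(t)\|_{L^\infty}\le\poly$. So $\log\Theta$ is Lipschitz in $(x,t)$ with constant $\poly$, and the integral bound implies the pointwise one.
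\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Take $N=1+2/c$, so that $\sum_n\hbar_n^N<\infty$. Almost surely $\sup_\hbar\|A^\hbar\|_B<\infty$. Let $K$ and $t_0$ run through the positive integers. Lemmas \ref{lem:resolvent} and \ref{lem:later}, the bound \eqref{Gamma.R} and the Borel--Cantelli lemma then show that each fixed $\lam$ is almost surely regular. Fubini's theorem completes the proof.
\end{proof}

\section{The Limit for the Derivative Equation}\label{sec:DNLS}

This section contains the proof of Theorem \ref{thm:DNLS}. We show that the mass on a half-line bounds the growth of the corresponding Jost solution, and that data with $S'\ge0$ asymptotically saturate this bound. Conservation of the mass and of $a$ then forces $\hbar\log\Theta\to0$ at all times. We write $d\varpi=|\lam|^{-2}d^2\lam$.

\subsection{A consequence of the trace formula}

For $\lam>0$ the $x$-equation preserves $|\psi|^2$, and for $\lam<0$ it preserves $|\psi_1|^2-|\psi_2|^2$. Hence $|a|\le1$ on the positive axis and $|a|\ge1$ on the negative axis. For potentials in $H^{2,2}$, the functions $a$ and $m^\pm$ are bounded and continuous on $\overline{\C^+}$; see \cite[\S3.1]{JLPS}, where the spectral problem is written in a unitarily equivalent gauge.

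For a dense set of Schwartz potentials, $a$ has finitely many zeros $\lam_j\in\C^+$, and
\[
\frac1\hbar\|u\|_{L^2}^2=4\sum_j\arg\lam_j-\frac2\pi\int_\R\frac{\log|a(\lam)|}{\lam}\,d\lam ,\qquad 0<\arg\lam_j<\pi
\]
(see \cite[\S2.1]{BP}; the exponentiated form is in \cite[\S7.2]{JLPS}). The zeros and the two half-axes all contribute nonnegative amounts. By Fatou's lemma, every $u\in H^{2,2}$ satisfies
\begin{equation}\label{trace}
\hbar\int_{-\infty}^0\log|a|\,\frac{d\lam}{|\lam|}\le\frac\pi2\|u\|_{L^2}^2 .
\end{equation}

Let $\mathcal P\ge0$ be the Poisson integral of $\hbar\,\one_{\lam<0}\log|a|$. The Poisson kernel with pole at $-s<0$ has integral $\phi/(\pi s)$ against $dr/r$ along the ray $\lam=re^{i\phi}$. So \eqref{trace} and the maximum principle give
\begin{equation}\label{Poisson}
\int_{\C^+}\mathcal P\,d\varpi\le\frac{\pi^2}4\|u\|_{L^2}^2,\qquad \hbar\log|a|\le\mathcal P .
\end{equation}

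\begin{lemma}\label{lem:sumrule}
Let $u\in L^1\cap L^2$, and let $N_+$ and $N_-$ be its masses to the right and to the left of $x$. Then
\[
\hbar\int_{\C^+}\log^+\frac{|m^\pm(x,\lam)|}{\sqrt2}\,d\varpi\le\frac{\pi^2}4N_\pm .
\]
\end{lemma}

\begin{proof}
Consider $m^+$; the other case is symmetric. By continuity in the potential and Fatou's lemma, we may assume that $u\in C_0^\infty(x,\infty)$. Then $m_2^+(x,\lam)=a(\lam)$. So $|m^+|=1$ for $\lam>0$, and $|m^+|\le\sqrt2\,|a|$ for $\lam<0$. The bounded subharmonic function $\hbar\log^+(|m^+|/\sqrt2)$ is therefore at most $\mathcal P$, and \eqref{Poisson} applies.
\end{proof}

\subsection{The initial time}

Since $S'\ge0$, the radicand in \eqref{hy} equals $(\lam+c)^2-\varrho^2$, where
\[
c=\tfrac12(S'+|A|^2),\qquad \varrho=\tfrac12|A|\sqrt{|A|^2+2S'}\in[0,c].
\]
Take the branch of the root that behaves like $\lam$ at infinity, and put
\[
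w(\lam)=\sqrt{(\lam+c)^2-\varrho^2}-(\lam+c).
\]
This function is holomorphic off a segment of $(-\infty,0]$. It satisfies $|w|\le\varrho\le C|A|$, and $\imag w\ge0$ on $\C^+$. The integrand in \eqref{hy} is $|\imag w|$. It follows that $h_y$ is continuous on $\C$ and vanishes at infinity. Uniformly in $\lam$, it is Lipschitz in $y$ and converges as $y\to\pm\infty$.

The integral $\int_0^\infty\imag w(re^{i\phi})\,dr/r$ vanishes at $\phi=0$. Its derivative in $\phi$ is $w(\infty)-w(0)=c-\frac12S'=\frac12|A|^2$. Integrating in $\phi$ and $y$ gives
\begin{equation}\label{saturate}
\int_{\C^+}h_{-\infty}\,d\varpi=\frac{\pi^2}4\|A\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lem:WKB}
Locally uniformly on $\C^+$, we have $\hbar\log|m^+(y,0,\cdot)|\to h_y$ and $\hbar\log|a|\to h_{-\infty}$.
\end{lemma}

\begin{proof}
After we remove the factor $e^{iS\sigma_3/2\hbar}$, the coefficient matrix of the $x$-equation is independent of $\hbar$. Its eigenvalues are $\mp ir$, where $r=\lam+c+w$ and $\imag r\ge\imag\lam$. With $b=\zeta/(i(\lam+\frac12S'+r))$, it is diagonalized by the matrix
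\[
\begin{pmatrix}1&bA\\ b\bar A&1\end{pmatrix}.
\]
This matrix is bounded, has a bounded inverse, and tends to the identity at $\pm\infty$. Its derivative is in $L^1\cap L^\infty$, because $A$ and $A'$ are.

In the new basis the equation reads $\hbar\varphi'=(-ir\sigma_3+\hbar E)\varphi$, with $E\in L^1\cap L^\infty$. For small $\hbar$ the quantity $|\varphi_1|^2-|\varphi_2|^2$ is increasing, so the solution that decays at $+\infty$ has $|\varphi_1|\le|\varphi_2|$. Hence $\hbar(\log|\varphi_2|)'=-\imag r+O(\hbar\|E\|)$. It follows that $\hbar\log|m^+(y,0)|=h_y+O(\hbar)$ uniformly in $y$. Finally, $|m^+(y,0)|\to|a|$ as $y\to-\infty$.
\end{proof}

\subsection{Later times}

\begin{proof}[Proof of Theorem \ref{thm:DNLS}]
Fix $P=(x,t)$ and any sequence $\hbar\to0$.

\emph{Step 1: limits in $\C^+$.} By Lemma \ref{lem:sumrule}, the subharmonic functions $\hbar\log|m^\pm(P)|$ are locally bounded above. Their sum is at least $\hbar\log|a|$, which converges. Along a subsequence they therefore converge in $L^1_\loc(\C^+)$ to subharmonic functions $h^\pm$, and $h^++h^-\ge h_{-\infty}$. We may also assume that the masses on the two sides of $x$ converge to numbers $N_\pm$. By \eqref{saturate}, Lemma \ref{lem:sumrule} and Fatou's lemma,
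\[
\frac{\pi^2}4\|A\|_{L^2}^2=\int h_{-\infty}\,d\varpi\le\int(h^+)_+\,d\varpi+\int(h^-)_+\,d\varpi\le\frac{\pi^2}4(N_++N_-).
\]
The two ends are equal, by conservation of mass. So equality holds at each step:
\begin{equation}\label{rigid}
h^\pm\ge0,\qquad h^++h^-=h_{-\infty},\qquad N_+=\frac4{\pi^2}\int_{\C^+}h^+\,d\varpi .
\end{equation}
Since $h_{-\infty}$ is harmonic on $\C^+$, so is $h^+$. Also $\hbar\log\Theta(P)\to0$ in $L^1_\loc(\C^+)$. As the sequence and the point were arbitrary, this last statement holds as $\hbar\downarrow0$ at every point of space-time.

\emph{Step 2: crossing the real axis.} Extend $h=h^+$ to $\C\setminus\R$ by $h(\bar\lam)=h(\lam)$. We verify condition (ii) of Problem \ref{P2}. The transfer matrix $T=T(P,(y,0))$ obeys
\[
T(-\zeta)=\sigma_3T(\zeta)\sigma_3,\qquad T(\bar\zeta)=(T(\zeta)^*)^{-1}.
\]
So $d^\hbar=\hbar\log\|T\|\ge0$ is a subharmonic function of $\lam$ on all of $\C$, and it is invariant under conjugation. By Step 1 and Lemmas \ref{lem:transfer} and \ref{lem:WKB}, $d^\hbar\to|\Psi-\Psi_y|$ in $L^1_\loc(\C\setminus\R)$. By compactness of subharmonic functions on $\C$, it remains to bound $d^\hbar$ in $L^1$ on bounded subsets of $\C^+$.

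In view of \eqref{T.bound}, it suffices to bound $\hbar\log^+|m^\pm|$ and $\hbar\log^+(1/|a|)$. The first is covered by Lemma \ref{lem:sumrule}. The second is at most $\mathcal P-\hbar\log|a|$. This is a nonnegative superharmonic function, and it is bounded in $L^1_\loc(\C^+)$ by \eqref{Poisson} and Lemma \ref{lem:WKB}. For such a function, the integral over a bounded subset of $\C^+$ is controlled by the integral over a fixed disc. Indeed, this holds uniformly for $G(\cdot,z)$, for the Poisson kernels and for $\imag\lam$, and the Riesz representation gives the general case. Thus $h$ solves Problem \ref{P2}.

\emph{Step 3: uniqueness.} Let $h$ and $\tilde h$ solve Problem \ref{P2}, with corresponding functions $\Psi$ and $\widetilde\Psi$. We apply Lemma \ref{lem:compare} on $\Omega=\C$. The function $|\Psi-\Psi_y|$ is subharmonic and locally bounded, so it is in $H^1_\loc(\C)$. Hence $\Psi-\Psi_y$ is locally in $H^1$ up to the real axis from either side. Being invariant under conjugation, it is in $H^1_\loc(\C)$. This gives hypothesis (i).

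On a compact set, for large $Y$, we have
\[
\Psi-\Psi_Y\le h_Y,\qquad \Psi-\Psi_{-Y}\ge-(h_{-\infty}-h_{-Y}),
\]
and likewise for $\widetilde\Psi$. The right sides tend to $0$ uniformly as $Y\to\infty$, and $\Psi_y$ is Lipschitz in $y$, uniformly on the compact set. This gives hypothesis (ii).

So $|h-\tilde h|$ is subharmonic on $\C$. It is bounded by $h_{-\infty}$, which vanishes at infinity, and hence $h=\tilde h$. All subsequences in Step 1 thus produce the same $h$, and \eqref{rigid} gives the limit of the mass.
\end{proof}

\appendix

\section{Gaussian Integration by Parts}\label{app}

For $Y:B\to H$ we write $YF=DF[Y]$. The $C^2$ norms below refer to Fr\'echet derivatives on $B$.

\begin{lemma}\label{lem:gauss}
Let $\chi,F:B\to\R$ and $Y_1,Y_2:B\to H$ be bounded, with bounded derivatives up to order three. Then
\[
\big|\E\big[(\chi\,Y_1(Y_2F))(\xi)\big]\big|\le C\,\|\chi\|_{C^2}\|Y_1\|_{C^2}\|Y_2\|_{C^2}\,\sup|F|,
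\]
where $C$ depends only on the Hilbert--Schmidt norm of the inclusion $H\subset B$.
\end{lemma}

\begin{proof}
Let $\mathbb D^{j,2}$ be the Gaussian Sobolev spaces, and let $\delta$ be the adjoint of the derivative, so that $\E[Yf]=\E[f\,\delta(Y)]$. The operator $\delta$ is bounded from $\mathbb D^{j,2}(H)$ to $\mathbb D^{j-1,2}$ \cite[Proposition 1.5.7]{Nu}. An orthonormal basis $(e_i)$ of $H$ satisfies $\sum\|e_i\|_B^2<\infty$. So a bounded multilinear map on $B$ restricts to a Hilbert--Schmidt map on $H$, and the $C^j$ norm controls the $\mathbb D^{j,2}$ norm. Now
\[
\E[\chi\,Y_1(Y_2F)]=\E\big[F\,\delta\big(\delta(\chi Y_1)\,Y_2\big)\big],
\]
and
\[
\big\|\delta\big(\delta(\chi Y_1)Y_2\big)\big\|_{L^2}\le C\|Y_2\|_{C^1}\|\delta(\chi Y_1)\|_{\mathbb D^{1,2}}\le C\|Y_2\|_{C^1}\|\chi Y_1\|_{C^2}. \qedhere
\]
\end{proof}

\end{document}
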